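\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Hn}{\mathcal{H}^{n}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\ts}{\tilde{\sigma}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The Plateau problem for fully nonlinear curvature equations]{Generic partial regularity in the Plateau problem for fully nonlinear curvature equations}
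\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Plateau problem for non-variational curvature equations. In its simplest form, it asks for a hypersurface $\Sigma\subset\R^{n+1}$ with
$$
\left\{
\begin{array}{rclcl}
f(\kappa_1,\dots,\kappa_n)&=&c&\mbox{on}&\Sigma,\\
\partial\Sigma&=&\Gamma,&&
\end{array}
\right.
$$
where $f$ is uniformly elliptic and $\Gamma$ lies on the boundary of a uniformly convex domain. We assume no concavity, we allow $f$ to depend on the normal and on the position, and we do not require $\Sigma$ to be a graph or to be locally convex. In every dimension, for every such $\Gamma$ and almost every admissible $c$, we prove that the boundary of Perron's least supersolution has locally finite area and is an embedded $C^{1,\alpha}$ hypersurface outside a closed set of zero $n$-dimensional measure. For smooth equations it is smooth outside such a set. For translation invariant equations, the same holds for every admissible $c$ and almost every boundary in a one-parameter family. The main step is a flatness theorem which uses neither an energy nor a monotonicity formula.
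\end{abstract}

\maketitle

\section{Introduction}

This paper concerns existence and regularity of hypersurfaces with prescribed curvature and prescribed boundary. Given a closed set $\Gamma$ on the boundary of a bounded smooth domain $\Omega\subset\R^{n+1}$, $n\ge2$, and a constant $c$, we look for
\begin{equation}\label{P}\tag{$P_c$}
\Sigma\subset\Omega\quad\text{such that}\quad
\left\{
\begin{array}{rclcl}
F(A_\Sigma,\nu_\Sigma,X)&=&c&\mbox{on}&\Sigma,\\
\overline{\Sigma}\cap\partial\Omega&=&\Gamma.&&
\end{array}
\right.
\end{equation}
Here $\nu_\Sigma$ is the unit normal, $A_\Sigma$ is the second fundamental form, and $F$ is fully nonlinear and uniformly elliptic along the tangent plane.

In general \eqref{P} is not an Euler--Lagrange equation, so the direct method is unavailable. Perron's method produces a set which solves the equation in the viscosity sense. The difficulty is to show that its boundary is a hypersurface: nothing bounds its area, or prevents it from having many sheets joined by tiny necks. We show that, for almost every value of the data, it has locally finite area and is regular almost everywhere.

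\subsection{Main assumptions}

Let $P_\nu=\mathrm{Id}-\nu\otimes\nu$, let $|A|$ be the operator norm, and let $\mathscr{M}^{\pm}$ be Pucci's extremal operators with constants $0<\lambda\le\Lambda$. We assume that $F:\Sym(n+1)\times\mathbb{S}^n\times\overline\Omega\to\R$ satisfies:
\begin{itemize}
\item[(A0)] ({\bf Boundedness}) $|F(0,\nu,X)|\le\Lambda$.
\item[(A1)] ({\bf Uniform tangential ellipticity})
$$
\mathscr{M}^-\big(P_\nu(A-B)P_\nu\big)\le F(A,\nu,X)-F(B,\nu,X)\le\mathscr{M}^+\big(P_\nu(A-B)P_\nu\big).
$$
\item[(A2)] ({\bf Continuity of coefficients})
$$
|F(A,\nu,X)-F(A,\nu',X')|\le\Lambda(1+|A|)\big(|\nu-\nu'|+|X-X'|\big).
$$
\end{itemize}
By (A1), $F$ depends on $A$ only through $P_\nu AP_\nu$. After enlarging $\Lambda$, the class contains every symmetric Lipschitz function $f$ of the principal curvatures with $\lambda\le\partial_if\le\Lambda$. It also contains the Bellman and Isaacs operators built from uniformly elliptic, uniformly Lipschitz coefficients $a^{ij}(\nu,X)$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$.

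We write $\partial\Omega=D\cup\Gamma\cup D'$, where $D$ and $D'$ are disjoint, non-empty and relatively open, and $\Gamma=\overline D\cap\overline{D'}$. The set $\Gamma$ need not be smooth, and it may be empty. Let $\nu_\Omega$ be the outer normal of $\Omega$ and $A_\Omega$ its second fundamental form, positive for balls. We call $c$ \emph{admissible} if the barrier conditions
\begin{equation}\label{B}
F(-A_\Omega,-\nu_\Omega,X)<c\ \text{ on }D,\qquad F(A_\Omega,\nu_\Omega,X)>c\ \text{ on }D'
\end{equation}
hold. The admissible values form an interval. If $\Omega$ is uniformly convex and $F(0,\cdot,\cdot)=0$, it contains every $c$ with $|c|<\lambda\min\tr A_\Omega$, whatever $\Gamma$ is.

\subsection{Statement of main results}

For $\phi\in C^2$ with $\nabla\phi(X)\ne0$, the curvature of the level set of $\phi$ through $X$ is
$$
\FF[\phi](X):=F\Big(\frac{D^2\phi}{|\nabla\phi|},\frac{\nabla\phi}{|\nabla\phi|},X\Big).
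$$
All test functions below are $C^2$ and have non-zero gradient at the point considered.

\begin{definition}[{\bf Viscosity solution}]
A relatively closed set $T\subset\Omega$ is a \emph{$c$-barrier at $X\in T$} if $\FF[\phi](X)\ge c$ whenever $\phi|_T$ has a local minimum at $X$. An open set $E\subset\Omega$ is a \emph{supersolution} of $F=c$ if $\Omega\setminus E$ is a $c$-barrier at each of its points. It is a \emph{subsolution} if $\FF[\phi](X)\le c$ whenever $\phi|_{\overline E}$ has a local maximum at $X\in\overline E\cap\Omega$.
\end{definition}

\begin{definition}[{\bf Perron solution}]
A supersolution $E$ is a \emph{Perron solution} if the only supersolution $E'\subset E$ with $E\setminus E'\Subset\Omega$ is $E$ itself.
\end{definition}

Perron solutions are also subsolutions (Lemma \ref{cut}). Put $\Sigma=\Omega\cap\partial E$. We say that $\Sigma$ \emph{spans} $\Gamma$ if
$$
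\overline{\Omega\setminus E}\cap D=\emptyset=\overline E\cap D'.
$$
In that case $\Sigma$ separates $D$ from $D'$ in $\Omega$, and $\overline\Sigma\cap\partial\Omega=\Gamma$.

A point of $\Sigma$ is \emph{regular} if near it, after a rotation, $E$ is the subgraph of a $C^{1,\alpha}$ function. Here $\alpha\in(0,1)$ is the universal exponent of Lemma \ref{pert}. The other points form a relatively closed set $\Sing(\Sigma)$. We call $\Sigma$ \emph{partially regular} if
\begin{itemize}
\item[(1)] $\Hn(\Sigma\cap\Omega')<\infty$ for every $\Omega'\Subset\Omega$;
\item[(2)] $\Hn(\Sing(\Sigma))=0$;
\item[(3)] when $F\in C^\infty$, there is a relatively closed $\Hn$-null set outside of which $\Sigma$ is an embedded $C^\infty$ hypersurface solving the equation classically.
\end{itemize}

In our first result the boundary is fixed.

\begin{theorem}[{\bf Plateau problem for almost every curvature}]\label{T1}
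Assume (A0)--(A2). For every admissible $c$ there is a Perron solution $E_c$ of $F=c$ whose boundary $\Sigma_c$ spans $\Gamma$. For almost every admissible $c$, the set $\Sigma_c$ is partially regular.
\end{theorem}

When $\Gamma=\emptyset$, this produces a compact partially regular hypersurface of finite area between the barriers $D$ and $D'$. Next we fix the curvature, for instance $c=0$, and move the boundary.

\begin{theorem}[{\bf Plateau problem for almost every boundary}]\label{T2}
Assume (A0)--(A2), with $F$ independent of $X$, and let
$$
F(-A_\Omega,-\nu_\Omega)<c<F(A_\Omega,\nu_\Omega)\quad\text{on }\partial\Omega.
$$
Let $g\in C^\infty(\partial\Omega)$. For almost every $s\in(\min g,\max g)$ there is a Perron solution of $F=c$ whose boundary spans $\Gamma_s=\{g=s\}$, has finite total $\Hn$-measure, and is partially regular.
\end{theorem}

Both theorems follow from a local result on ordered families of solutions.

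\begin{definition}[{\bf Perron family}]
Let $J$ be an interval and $c:J\to\R$ a Lipschitz function. Perron solutions $E_s$ of $F=c(s)$, $s\in J$, form a \emph{Perron family} if there is a locally Lipschitz \emph{level function} $u:\Omega\to\R$ such that
\begin{equation}\label{level}
\{u<s\}\subset E_s\subset\{u\le s\}\quad\text{for all }s\in J.
\end{equation}
\end{definition}

\begin{theorem}[{\bf Partial regularity}]\label{T3}
Assume (A0)--(A2). In any Perron family, $\Sigma_s=\Omega\cap\partial E_s$ is partially regular for almost every $s$.
\end{theorem}

The core of the paper is the flatness theorem below. We write $X=(x,z)\in\R^n\times\R$. Balls of $\R^{n+1}$ are denoted by $B_r$, balls of $\R^n$ by $B'_r$, and the Lebesgue measure of a set $S$ by $|S|$.

\begin{theorem}[{\bf Flatness implies regularity}]\label{T4}
Assume (A0)--(A2) in $\Omega=B_2$. For every $\KK\ge1$ there is $\e_0=\e_0(n,\lambda,\Lambda,\KK)>0$ with the following property. Let $(E_t)_{|t|\le1}$ be a Perron family such that $u$ and $c$ are $1$-Lipschitz and $|c|\le1$. Suppose that
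\begin{align}
&|u(x,z)-bz|\le\e_0\ \text{ in }B_2,\quad\text{for some }b\in[1/\KK,1],\label{H1}\\
&|\{|u|\le t\}|\le\KK t\ \text{ for }0<t\le1.\label{H2}
\end{align}
Then there is $w\in C^{1,\alpha}_{\rm loc}(B'_{1/4})$ such that
$$
E_0=\{z<w(x)\}\quad\text{and}\quad\{u=0\}=\{z=w(x)\}\qquad\text{in }B'_{1/4}\times(-1,1).
$$
\end{theorem}

The constant $\KK$ may be arbitrarily large, so \eqref{H2} does not say that $\Sigma_0$ has one sheet. Nor does the equation: if $F(0,\cdot,\cdot)=0$, then $\{z<-\e\}\cup\{0<z<\e\}$ is a subsolution and a supersolution of $F=0$. It is minimality that removes the extra sheets.

We stress that Theorems \ref{T1} and \ref{T2} are generic statements. We do not prove partial regularity for the exceptional values of $c$ or $s$; see Section \ref{final}.

\subsection{Motivations and state of the art}

\subsubsection{The Plateau problem for curvature equations}
The problem of spanning a given boundary by a hypersurface with $f(\kappa)=c$ is open in general; see \cite{GS04,Cruz}. The results known to us rely on one of three additional structures.

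The first is a preferred parametrization. Caffarelli, Nirenberg and Spruck \cite{CNS} and Trudinger \cite{Tru} solve the Dirichlet problem for graphs with concave $f$. Cruz \cite{Cruz} treats radial graphs, and Benedetti \cite{Ben} applies Perron's method to exterior Weingarten graphs in $\R^3$. Caffarelli and Wang \cite{CW} prove interior gradient estimates for uniformly elliptic equations $F(A,\nu)=0$. For surfaces with a constant ratio of principal curvatures, Skopenkov and Yorov \cite{SY} obtain solutions near a given minimal surface.

The second is local convexity, as in the work of Guan and Spruck \cite{GS02,GS04}, Trudinger and Wang \cite{TW}, and Smith \cite{Smith}.

The third is an energy. For elliptic parametric integrals, Almgren \cite{Alm} proved existence and regularity almost everywhere, and the singular set of minimizing hypersurfaces was estimated in \cite{SSA}. The closest precedents for Theorem \ref{T1} are the theorems of Andersson and Metzger \cite{AM} and Eichmair \cite{Eich} on marginally outer trapped surfaces. In particular, \cite{Eich} solves a non-variational Plateau problem by Perron's method, under barrier conditions of the form \eqref{B}. There the principal part of the equation is the mean curvature, and the solutions almost minimize area.

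Our results require none of these structures. In the area-based cases just mentioned, the classical theorems are stronger than ours. To our knowledge, no partial regularity theorem was previously available for non-graphical solutions of general equations satisfying (A0)--(A2).

\subsubsection{Regularity without an energy}
Caffarelli and C\'ordoba \cite{CaCo} and Savin \cite{Savin} developed the flatness theory of minimal surfaces by maximum principle methods. For sets, that theory still uses minimization of area to control the number of sheets. For functions solving nonconcave equations, singular solutions exist \cite{NV}, and Armstrong, Silvestre and Smart \cite{ASS} proved partial regularity by combining \cite{Savin} with $W^{2,\e}$ estimates. We use the same combination in the Appendix, once $\Sigma$ is known to be a graph.

We prove Theorem \ref{T4} by repeatedly halving the thickness of $\Sigma_0$. At most points, the lowest sheet of a nearby solution is very flat on a small disc. We attach a catenoid-shaped barrier to that disc, and minimality removes everything above it. Thus the thickness is small on most vertical lines. It is also, after an exponential transformation, a subsolution of a uniformly elliptic inequality, and so it is small on all of them.

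Several ingredients come from elsewhere. Comparing a least supersolution with a barrier is the usual route to non-degeneracy in free boundary problems; see Caffarelli \cite{C3} and, for singularly perturbed fully nonlinear equations, \cite{RT,SJR}. The iteration, with a summable loss in the Lipschitz constant and in the domain, follows the scheme of \cite{C2}. Deformations by balls of variable radius go back to \cite{C1} and are related to the normal perturbations of \cite{Kor,CW}. The matrix inequality in Lemma \ref{sums} is due to Ishii and Lions \cite{IL}, and the translation argument in Proposition \ref{lip2} is Walsh's \cite{Walsh}. Working with almost every level set of a Lipschitz function is an idea familiar from Evans and Spruck \cite{ES}.

\section{Background results}

The following facts come directly from the definitions. A closed set is a $c$-barrier at its interior points. If it is a $c$-barrier at $X$, then so is any larger closed set. By (A1), the set $\{\phi\ge0\}$ is a $c$-barrier at a point where $\phi=0$ and $\FF[\phi]\ge c$. Finally, the restriction of a Perron solution to a smaller open set is a Perron solution.

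\begin{lemma}[{\bf Cutting principle}]\label{cut}
Let $E$ be a Perron solution of $F=c$. If a compact set $Z\subset\Omega$ is a $c$-barrier at every point of $Z\cap E$, then $Z\cap E=\emptyset$. Moreover, $E$ is a subsolution.
\end{lemma}

\begin{proof}
The set $E\setminus Z$ is a supersolution, so it equals $E$. Suppose next that $\phi|_{\overline E}$ has a local maximum $0$ at $X_0\in\Omega$ and that $\FF[\phi](X_0)>c$. Subtracting $|X-X_0|^4$, we find $r,\iota>0$ such that $\FF[\phi]>c$ in $\overline B_r(X_0)\subset\Omega$ and $\phi<-\iota$ on $\overline E\cap\partial B_r(X_0)$. Then $Z=\{\phi\ge-\iota\}\cap\overline B_r(X_0)$ meets $E$ and contradicts the first assertion.
\end{proof}

We now write the equation for graphs. For $M\in\Sym(n)$ and $\xi\in\R^n$, put $\langle\xi\rangle=\sqrt{1+|\xi|^2}$ and
$$
G(M,\xi,X):=-F\Big(-\frac{\mathrm{diag}(M,0)}{\langle\xi\rangle},\frac{(-\xi,1)}{\langle\xi\rangle},X\Big),
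$$
so that $\FF[z-\varphi(x)]=-G(D^2\varphi,D\varphi,X)$. Let $\PP^\pm$ be Pucci's operators on $\Sym(n)$ with constants $\lambda/3$ and $\Lambda$. For $|\xi|,|\xi'|\le1$, assumptions (A0)--(A2) give $|G(0,\xi,X)|\le\Lambda$ and
\begin{equation}\label{G}
\begin{gathered}
\PP^-(M-N)\le G(M,\xi,X)-G(N,\xi,X)\le\PP^+(M-N),\\
|G(M,\xi,X)-G(M,\xi',X')|\le C(1+|M|)\big(|\xi-\xi'|+|X-X'|\big).
\end{gathered}
\end{equation}

The next estimates are \cite[Theorem 4.8 and Lemma 7.8]{CC}, after scaling and covering. For the third, see also \cite[Proposition 3.1]{ASS}. Inequalities are meant in the viscosity sense.

\begin{theorem}[{\bf Krylov--Safonov and $W^{2,\e}$ estimates}]\label{KS}
There are universal $p,\mu,C>0$ such that the following hold for $v\in C(B'_{2r})$ and $k\ge0$.
\begin{itemize}
\item[(1)] If $v\ge0$ and $\PP^-(D^2v)\le k$, then $\big(\fint_{B'_r}v^p\big)^{1/p}\le C(\inf_{B'_r}v+kr^2)$.
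\item[(2)] If $\PP^+(D^2v)\ge-k$ in $B'_r$, then $v(0)\le C\big(\fint_{B'_r}v^++kr^2\big)$.
\item[(3)] Let $\PP^-(D^2v)\le k$, $\osc v\le kr^2$ and $a\ge Ck$. For all $x\in B'_r$ outside a set of measure at most $C(k/a)^\mu r^n$, there is an affine $\ell$ with
\begin{equation}\label{contact}
\ell(x)=v(x),\qquad v\ge\ell-\tfrac a2|\cdot-x|^2\ \text{ in }B'_{2r}.
\end{equation}
\end{itemize}
\end{theorem}

We denote by $\overline J^{2,\pm}$ the closures of the second order semijets \cite{CIL}.

\begin{lemma}[{\bf Doubling of variables}]\label{sums}
Let $w,v$ be continuous and $\omega>0$. Suppose that $w(x)-v(y)-|x-y|^2/(2\omega)$ has a local maximum at $(\bar x,\bar y)$. Then there are $(\xi,M)\in\overline J^{2,+}w(\bar x)$ and $(\xi,N)\in\overline J^{2,-}v(\bar y)$ with
$$
N\ge M\qquad\text{and}\qquad\tr(N-M)\ge\tfrac\omega6|N|^2.
$$
\end{lemma}

\begin{proof}
By \cite[Theorem 3.2]{CIL} there are such jets with $|N|\le3/\omega$ and
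$$
Me\cdot e-Ne'\cdot e'\le\tfrac3\omega|e-e'|^2\quad\text{for all }e,e'\in\R^n.
$$
The choice $e'=e-\frac\omega6Ne$ gives $(N-M)e\cdot e\ge\frac\omega6|Ne|^2$.
\end{proof}

\section{Existence and Lipschitz estimates}

Let $d$ be the distance to $\partial\Omega$. On $\partial\Omega$ we have $\nabla d=-\nu_\Omega$ and $D^2d=-A_\Omega$. Given a relatively open set $D\subset\partial\Omega$, let $\mathscr S(c,D)$ be the class of supersolutions $E$ of $F=c$ with $\overline{\Omega\setminus E}\cap D=\emptyset$. This class contains $\Omega$. Define
$$
E(c,D):=\operatorname{int}\bigcap\mathscr S(c,D).
$$
This set is non-decreasing in $c$ and in $D$.

\begin{proposition}[{\bf Existence of Perron solutions}]\label{exist}
If \eqref{B} holds with $D'=\partial\Omega\setminus\overline D$, then $E(c,D)$ belongs to $\mathscr S(c,D)$, is a Perron solution, and its closure does not meet $D'$.
\end{proposition}

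\begin{proof}
The complement $T$ of $E(c,D)$ in $\Omega$ is the relative closure of the union of the sets $\Omega\setminus E$, with $E\in\mathscr S(c,D)$. A strict local minimum of a test function on $T$ is a limit of local minima on these sets. Hence $E(c,D)$ is a supersolution.

For $X_0\in\partial\Omega$, put $\phi=d+\iota|X-X_0|^2$ and $U=\Omega\cap\overline B_r(X_0)$, with $\iota,r>0$ small. If $X_0\in D$, then $\FF[\phi]<c$ in $U$, and $U\setminus E$ is compact for every $E\in\mathscr S(c,D)$. The function $\phi$ cannot attain its minimum over $U\setminus E$ inside $B_r(X_0)$, and $\phi\ge\iota r^2$ on $\Omega\cap\partial B_r(X_0)$. Therefore $U\cap\{\phi<\iota r^2\}\subset E$. This neighborhood does not depend on $E$, so $E(c,D)$ is the least element of $\mathscr S(c,D)$. In particular it is a Perron solution.

If $X_0\in D'$, then $\FF[-\phi]>c$ in $U$. Hence $\Omega\setminus(U\cap\{\phi\le\iota r^2/2\})$ belongs to $\mathscr S(c,D)$, and $X_0\notin\overline{E(c,D)}$.
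\end{proof}

\subsection{Dependence on the curvature}

\begin{proposition}[{\bf Lipschitz estimate in $c$}]\label{lip1}
For every compact interval $J$ of admissible values, the sets $E_c=E(c,D)$, $c\in J$, form a Perron family.
\end{proposition}

\begin{proof}
Fix a compact set $S\subset\Omega$. We claim that there are $L,\tau_0>0$ such that, for $0<\tau\le\tau_0$ and $c,c'\in J$ with $c'\ge c+L\tau$,
\begin{equation}\label{sep}
Y\in S\setminus E_{c'}\quad\Longrightarrow\quad\overline B_\tau(Y)\cap E_c=\emptyset.
\end{equation}
Define $u(X)=\inf\{c\in J:X\in E_c\}$, with $\inf\emptyset=\max J$. Then \eqref{level} holds. The claim gives $|u(X)-u(Y)|\le L|X-Y|$ for $X,Y\in S$ with $|X-Y|\le\tau_0$, which proves the proposition.

To prove \eqref{sep}, take $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$, $\zeta=1$ on $S$ and $|\nabla\zeta|^2\le C\zeta$. In this proof, constants may depend on $\zeta$. For small $\tau$, the set
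$$
T=\bigcup_{Y\in\Omega\setminus E_{c'}}\overline B_{\tau\zeta(Y)}(Y)
$$
is relatively closed in $\Omega$ and agrees with $\Omega\setminus E_{c'}$ near $\partial\Omega$. It suffices to show that $T$ is a $(c'-L\tau)$-barrier at each of its points, for then $\Omega\setminus T\in\mathscr S(c,D)$.

Let $\phi|_T$ have a local minimum at $X_0\in\overline B_\rho(Y_0)$, where $Y_0\notin E_{c'}$ and $\rho=\tau\zeta(Y_0)$. If $\rho=0$ there is nothing to prove, so let $\rho>0$. We may assume that
$$
\phi(X)=\nu\cdot(X-X_0)+\tfrac12A(X-X_0)\cdot(X-X_0),\qquad|\nu|=1,\quad A\nu=0.
$$
Indeed, a general test function with unit gradient $\nu$ can be replaced by this one, with $A=P_\nu D^2\phi(X_0)P_\nu+\iota P_\nu$, and then $\iota\to0^+$. Minimality on the ball forces $X_0=Y_0-\rho\nu$. Put
$$
m=\frac1{2+2\rho|A|},\qquad e(Y)=\frac{\nu+mA(Y-Y_0)}{|\nu+mA(Y-Y_0)|},\qquad\psi(Y)=\phi\big(Y-\tau\zeta(Y)e(Y)\big).
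$$
Then $\psi|_{\Omega\setminus E_{c'}}$ has a local minimum at $Y_0$. At that point $\nabla\psi=\nu-\tau\nabla\zeta$ and $D^2\psi=A'-\tau D^2\zeta$, where
$$
A'=(\mathrm{Id}-\rho mA)^2A+\rho m^2A^2=A-\rho mA^2\big(2\,\mathrm{Id}-m(\mathrm{Id}+\rho A)\big).
$$
Since $|m(\mathrm{Id}+\rho A)|\le\frac12$, we have $A'\le A-\rho mA^2$ and $|A'|\le3|A|$. Moreover $\rho+\tau|\nabla\zeta(Y_0)|\le C\sqrt{\tau\rho}$. By (A1) and (A2),
$$
c'\le\FF[\psi](Y_0)\le F(A,\nu,X_0)+C\tau+C\sqrt{\tau\rho}\,|A|-\lambda\rho m|A|^2.
$$
If $\rho|A|\le1$, then $m\ge\frac14$, and the last two terms add up to at most $C\tau$. If $\rho|A|>1$, then $\rho m|A|\ge\frac14$, and their sum is negative for small $\tau$. In both cases $\FF[\phi](X_0)\ge c'-L\tau$.
\end{proof}

\subsection{Dependence on the boundary}

\begin{proposition}[{\bf Lipschitz estimate in $s$}]\label{lip2}
Under the hypotheses of Theorem \ref{T2}, the sets $E^s=E(c,\{g<s\})$, $s\in J=(\min g,\max g)$, form a Perron family whose level function is Lipschitz in all of $\Omega$.
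\end{proposition}

\begin{proof}
Extend $g$ to a smooth compactly supported function on $\R^{n+1}$. Choose $d_0$ small and then $k$ large, so that $kd_0>\osc g$ and
$$
\FF[g+kd]<c<\FF[g-kd]\quad\text{in }\Omega\cap\{d\le d_0\}.
$$
For $s\in J$ we have, in $\Omega$,
\begin{equation}\label{collar}
\{g+kd<s\}\subset E^s\subset\{g-kd<s\}.
\end{equation}
Indeed, if the minimum of $g+kd$ over $\overline{\Omega\setminus E^s}$ were less than $s$, it would be attained in $\{0<d<d_0\}$, contradicting the supersolution property. The set on the right belongs to $\mathscr S(c,\{g<s\})$.

Let $L=k+\|\nabla g\|_\infty$, let $h\in\R^{n+1}$, and let $s,t\in J$ satisfy $t>s+L|h|$. Put $T=\overline{\Omega\setminus E^t}$ and
$$
E'=\{X\in E^s:X+h\notin T\}.
$$
By \eqref{collar}, $g+kd\ge t$ on $T$. Hence $T-h$ does not meet $\partial\Omega\cap\{g<s\}$. Furthermore, if $X\in\Omega$ and $X+h\in T\cap\partial\Omega$, then $g(X)-kd(X)\ge t-L|h|>s$, so $X\notin E^s$. By translation invariance, $T-h$ is therefore a $c$-barrier at each of its points in $E^s$. It follows that $E'\in\mathscr S(c,\{g<s\})$, and so $E'=E^s$.

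Thus $X\in E^s$ and $X+h\in\Omega$ imply $X+h\in E^t$. The function $u(X)=\inf\{s\in J:X\in E^s\}$, with $\inf\emptyset=\sup J$, is then $L$-Lipschitz and satisfies \eqref{level}.
\end{proof}

\section{Geometric decay of the thickness}\label{decay}

Throughout this section, $(E_t)$ is a Perron family as in Theorem \ref{T4}, and \eqref{H2} is in force. With $p$ from Theorem \ref{KS}, fix
$$
\gamma=\frac p{n+p},\qquad\eta=\frac\gamma4,\qquad\beta=\frac\eta{4n}.
$$
Let $\CC_\varrho=\overline{B'_\varrho}\times[-1,1]$. A function $f$ on $\overline{B'_\varrho}$ \emph{traps the family with thickness $\e$ in $\CC_\varrho$} if
\begin{equation}\label{trap}
\CC_\varrho\cap\{z<f(x)\}\subset E_{-\sigma},\qquad\CC_\varrho\cap\overline{E_\sigma}\subset\{z\le f(x)+\e\},\qquad\sigma:=\e^{1+\eta}.
\end{equation}
The range of levels $\sigma$ is much smaller than the thickness $\e$. This is what will make \eqref{H2} effective for every $\KK$.

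\begin{proposition}[{\bf Halving the thickness}]\label{half}
There is $\e_1(n,\lambda,\Lambda,\KK)>0$ such that the following holds for $\e\le\e_1$, $\varrho\in[\frac12,1]$ and $\theta\in[0,\frac14]$. If a $\theta$-Lipschitz function $f$ with $|f|\le\frac14$ traps the family with thickness $\e$ in $\CC_\varrho$, then some $(\theta+\e^\beta)$-Lipschitz function $\tilde f$ with $f\le\tilde f\le f+\e$ traps it with thickness $\e/2$ in $\CC_{\varrho-\e^\beta}$.
\end{proposition}

The proof occupies the next three subsections. We set
$$
\delta=\e^\beta,\quad\theta'=\theta+\delta,\quad r=\delta^2,\quad R=\frac{2\e}\delta,\quad a=\e^{-1/2},\quad\ts=(\e/2)^{1+\eta}\le\frac\sigma2.
$$
The symbols $\ll$ and $o(1)$ refer to $\e\to0$, at rates depending only on $n,\lambda,\Lambda,\KK$. Since $\beta\le\gamma/16<1/16$, we have
\begin{equation}\label{scales}
\e\ll R\ll r\ll\delta,\qquad aR\ll\delta,\qquad ar\gg1,\qquad\frac{R(aR)^\gamma}\delta\ll\ts,\qquad\e^\eta\ll r^n.
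\end{equation}
For the fourth relation, note that its left side is at most $C\e^{1+\gamma/2-3\beta}$. We may assume that $\theta'\le\frac12$.

\subsection{Lipschitz envelopes}

For $|t|\le\sigma$ and $x\in\R^n$, define
\begin{align*}
v_t(x)&=\min\{z+\theta'|x-y|:(y,z)\in\CC_\varrho\setminus E_t\},\\
w_t(x)&=\max\{z-\theta'|x-y|:(y,z)\in\CC_\varrho\cap\overline{E_t}\}.
\end{align*}
These functions are $\theta'$-Lipschitz in $x$ and non-decreasing in $t$. Within $\CC_\varrho$,
\begin{equation}\label{sandwich}
\{z<v_t\}\subset E_t\quad\text{and}\quad\overline{E_t}\subset\{z\le w_t\}.
\end{equation}

\begin{lemma}\label{env}
In $\overline{B'_\varrho}$ we have $f\le v_t\le w_t\le f+\e$, and any point $(y,z)$ realizing $v_t(x)$ or $w_t(x)$ satisfies $|x-y|\le R/2$. If $|x|<\varrho-R$, then
\begin{align*}
(\xi,N)\in\overline J^{2,-}v_t(x)\ &\Longrightarrow\ G(N,\xi,Q)\le-c(t),\\
(\xi,M)\in\overline J^{2,+}w_t(x)\ &\Longrightarrow\ G(M,\xi,P)\ge-c(t),
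\end{align*}
for some points $P,Q$ within distance $2R$ of $(x,f(x))$. In particular, $\PP^-(D^2v_t)\le\Lambda+1$ in $B'_{\varrho-R}$.
\end{lemma}

\begin{proof}
Every vertical segment of $\CC_\varrho$ meets $\partial E_t$, so $v_t\le w_t$. If $(y,z)$ realizes $v_t(x)$, then $z\ge f(y)$, whence $v_t(x)\ge f(x)+\delta|x-y|$. Likewise, $w_t(x)\le f(x)+\e-\delta|x-y|$ for a point realizing $w_t(x)$. This proves the first assertions.

Let $\varphi$ touch $v_t$ from below at $x$, with $|x|<\varrho-R$, and let $Q=(y,z)$ realize $v_t(x)$. Then $Q$ is interior to $\CC_\varrho$ and within $2R$ of $(x,f(x))$. For $(y',z')\notin E_t$ near $Q$,
$$
z'+\theta'|x-y|\ge v_t(y'+x-y)\ge\varphi(y'+x-y),
$$
with equality at $Q$. Thus $z'-\varphi(y'+x-y)$ has a local minimum on the complement of $E_t$ at $Q$, and $G(D^2\varphi(x),D\varphi(x),Q)\le-c(t)$. The inequality passes to limiting jets by compactness. The argument for $w_t$ is symmetric, because $E_t$ is a subsolution. The last assertion follows from \eqref{G}, since $|\xi|\le\theta'$.
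\end{proof}

\subsection{Building barriers}

Fix $x_0\in\overline{B'_{\varrho-\delta}}$, so that $B'_{2r}(x_0)\Subset B'_{\varrho-R}$. We call $x\in B'_r(x_0)$ a \emph{contact point} of $v_t$ if \eqref{contact} holds for $v_t$ in $B'_{2r}(x_0)$, for some affine $\ell$.

\begin{lemma}[{\bf One sheet above a contact point}]\label{barrier}
Let $t,t-\ts\in[-\sigma,\sigma]$. If $x$ is a contact point of $v_t$, then $w_{t-\ts}(x)\le v_t(x)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the slope of $\ell$.} By Lemma \ref{env}, $v_t(y)-v_t(x)\le\e+\theta|y-x|$. Evaluating \eqref{contact} at distance $4R$ from $x$ in the direction of $D\ell$, we get
$$
|D\ell|\le\theta+\frac\e{4R}+2aR\le\theta+\frac\delta2.
$$

\emph{Step 2: flatness of $v_t$.} In $B'_{8R}(x)$, the function $q=v_t-\ell+\frac a2|\cdot-x|^2$ is non-negative and $2$-Lipschitz. It vanishes at $x$ and satisfies $\PP^-(D^2q)\le Ca$. Let $|y-x|\le2R$ and $m=q(y)$, so that $m\le4R$. Then $q\ge m/2$ in $B'_{m/4}(y)\subset B'_{4R}(x)$, and Theorem \ref{KS}(1) gives $m^p(m/R)^n\le C(aR^2)^p$. Consequently
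\begin{equation}\label{h}
|v_t-\ell|\le h:=CR(aR)^\gamma\quad\text{in }\overline{B'_{2R}}(x).
\end{equation}

\emph{Step 3: a disc outside $E_{t-\ts}$.} Let $|y-x|\le R$, and let $(y',z')\notin E_t$ realize $v_t(y)$. Then $|y'-x|\le2R$. By \eqref{h} and Step 1,
$$
\ell(y)-h-\big(\theta+\tfrac\delta2\big)|y-y'|\le v_t(y')\le z'\le\ell(y)+h-\theta'|y-y'|.
$$
Hence $|y-y'|\le4h/\delta$. The distance from $(y,\ell(y))$ to $(y',z')$ is then at most $9h/\delta$, which is less than $\ts$ by \eqref{scales}. As $u$ is $1$-Lipschitz and $u(y',z')\ge t$, we obtain $u(y,\ell(y))>t-\ts$. Therefore
\begin{equation}\label{disc}
\{(y,\ell(y)):|y-x|\le R\}\cap E_{t-\ts}=\emptyset.
\end{equation}

\emph{Step 4: the barrier.} Take $k=3n\Lambda/\lambda$ and define
$$
\psi(y)=\ell(y)+\Psi(|y-x|),\qquad\Psi(s)=\begin{cases}0,&0\le s\le R,\\[2pt]3\e\,\dfrac{1-(R/s)^k}{1-2^{-k}},&R<s\le2R.\end{cases}
$$
For $R<s=|y-x|<2R$, we have $\Psi'\approx\e/R=\delta/2$ and $\Psi''=-(k+1)\Psi'/s$. Thus $|D\psi|\le1$ and
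$$
\PP^+(D^2\psi)=\Big((n-1)\Lambda-\frac\lambda3(k+1)\Big)\frac{\Psi'}s\le-\frac\e{CR^2}.
$$
Since $\e/R^2\gg1$, \eqref{G} shows that $\FF[z-\psi]>1\ge c(t-\ts)$ over this annulus. Consider the compact set
$$
Z=\{(y,z):|y-x|\le2R,\ \psi(y)\le z\le1\}\subset\CC_\varrho.
$$
Its top lies above the graph of $f+\e$. So does its lateral boundary, where $z\ge\ell+3\e\ge f-h+3\e$. Neither meets $E_{t-\ts}$, by \eqref{trap}. Its flat bottom misses $E_{t-\ts}$ by \eqref{disc}. At the remaining boundary points, $Z$ is a $c(t-\ts)$-barrier. By Lemma \ref{cut}, $Z\cap E_{t-\ts}=\emptyset$.

A point $(y,z)$ realizing $w_{t-\ts}(x)$ has $|y-x|\le R/2$, and therefore $z\le\ell(y)$. We conclude that $w_{t-\ts}(x)\le\ell(y)-\theta'|x-y|\le\ell(x)=v_t(x)$.
\end{proof}

From now on, put
$$
w=w_{\ts},\qquad v=v_{-\ts},\qquad\omega=\e/8.
$$
Then $0\le w-v\le8\omega$ in $\overline{B'_\varrho}$.

\begin{lemma}[{\bf Small thickness in measure}]\label{measure}
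$|\{w-v>\omega\}\cap B'_r(x_0)|=o(1)\,r^n$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{KS}(3), with $k=C/r$, to $v_{2\ts}$ and $v_{-\ts}$. Outside a set of measure $C(ar)^{-\mu}r^n=o(1)r^n$, every point of $B'_r(x_0)$ is a contact point of both. At such points Lemma \ref{barrier} gives $w_{\ts}\le v_{2\ts}$ and $w_{-2\ts}\le v_{-\ts}$, so that
$$
w-v\le v_{2\ts}-w_{-2\ts}.
$$
By \eqref{sandwich} and \eqref{level}, the region $\{w_{-2\ts}<z<v_{2\ts}\}$ over $B'_\varrho$ is contained in $\{|u|\le\sigma\}$. Hence \eqref{H2} yields
$$
|\{v_{2\ts}-w_{-2\ts}>\omega\}\cap B'_\varrho|\le\frac{\KK\sigma}\omega=8\KK\e^\eta=o(1)\,r^n.\qedhere
$$
\end{proof}

\subsection{A differential inequality for the thickness}

The graphs of $v$ and $w$ have no curvature bound, so their equations cannot simply be subtracted. We use instead
$$
\Theta(x)=\max_{y\in\R^n}\Big\{w(x)-v(y)-\frac{|x-y|^2}{2\omega}\Big\}.
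$$
As $v$ is $\frac12$-Lipschitz, the maximum is attained with $|x-y|\le\omega$. In $B'_r(x_0)$,
\begin{equation}\label{Theta}
0\le w-v\le\Theta\le w-v+\omega\le9\omega.
\end{equation}

\begin{lemma}\label{sub}
There are universal $k,C>0$ such that $U=e^{k\Theta/\omega}$ satisfies $\PP^+(D^2U)\ge-C\delta^{-2}$ in $B'_r(x_0)$.
\end{lemma}

\begin{proof}
Let $\varphi$ touch $\Theta$ from above at $\bar x$, and let $\bar y$ realize $\Theta(\bar x)$. Lemma \ref{sums}, applied to $w-\varphi$ and $v$, provides
$$
(\xi+D\varphi,M+D^2\varphi)\in\overline J^{2,+}w(\bar x),\qquad(\xi,N)\in\overline J^{2,-}v(\bar y),
$$
with $N\ge M$ and $\tr(N-M)\ge\frac\omega6|N|^2$. Both gradients have norm at most $\frac12$. Let $P,Q$ be the points given by Lemma \ref{env}; they satisfy $|P-Q|\le5R$. Write $m=|D\varphi(\bar x)|+R$. By \eqref{G},
\begin{align*}
-c(\ts)&\le G(M+D^2\varphi,\xi+D\varphi,P)\\
&\le G(N,\xi,Q)+\PP^+(D^2\varphi)-\tfrac\lambda3\tr(N-M)+C(1+|N|)m\\
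&\le-c(-\ts)+\PP^+(D^2\varphi)-\tfrac{\lambda\omega}{18}|N|^2+C(1+|N|)m.
\end{align*}
Now $|c(\ts)-c(-\ts)|\le2\ts\le\omega\le m$ and $R=16\omega/\delta$. Young's inequality therefore gives
$$
\PP^+(D^2\varphi)\ge-C\frac{m^2}\omega\ge-C_1\frac{|D\varphi|^2}\omega-C_1\frac\omega{\delta^2},
$$
with $C_1$ universal. Take $k=3C_1/\lambda$. Every function touching $U$ from above is locally of the form $e^{k\varphi/\omega}$ with $\varphi$ as above. At the touching point,
$$
\PP^+\big(D^2e^{k\varphi/\omega}\big)\ge\frac k\omega e^{k\varphi/\omega}\Big(\PP^+(D^2\varphi)+\frac{\lambda k}{3\omega}|D\varphi|^2\Big)\ge-\frac{C_1ke^{9k}}{\delta^2},
$$
where we used \eqref{Theta}.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{half}}]
The function $V=(U-e^{2k})^+$ satisfies $\PP^+(D^2V)\ge-C\delta^{-2}$ and $V\le e^{9k}$ in $B'_r(x_0)$. By \eqref{Theta}, it vanishes wherever $w-v\le\omega$. Theorem \ref{KS}(2) and Lemma \ref{measure} give
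$$
V(x_0)\le o(1)+Cr^2\delta^{-2}=o(1).
$$
For small $\e$, it follows that $(w-v)(x_0)\le\Theta(x_0)\le3\omega<\e/2$. This holds for every $x_0\in\overline{B'_{\varrho-\delta}}$. By \eqref{sandwich} and Lemma \ref{env}, the function $\tilde f=v$ has the required properties.
\end{proof}

\subsection{Flatness implies regularity}

\begin{proof}[{\bf Proof of Theorem \ref{T4}}]
Let $\e\le\e_1$ be so small that $4\KK\e^\eta<1$ and $\theta_*:=\sum_{j\ge0}(2^{-j}\e)^\beta\le\frac18$, and put $\e_0=\e^{1+\eta}$. By \eqref{H1} and \eqref{level}, the constant $f_0=-\e/2$ traps the family with thickness $\e$ in $\CC_1$.

Iterating Proposition \ref{half}, we obtain $\theta_*$-Lipschitz functions $f_j$ which trap the family with thickness $2^{-j}\e$ in $\CC_{1/2}$. They satisfy $f_j\le f_{j+1}\le f_j+2^{-j}\e$, so $|f_j|\le2\e\le\frac14$ at every step. They increase uniformly to a $\theta_*$-Lipschitz function $w$. By \eqref{trap} and \eqref{level}, within $\CC_{1/2}$,
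$$
\{z<w\}\subset\{u<0\}\qquad\text{and}\qquad\{u\le0\}\subset\{z\le w\}.
$$
Since $u$ is continuous and $E_0$ is open, we get $\{u=0\}=\{z=w\}$ and $E_0=\{z<w\}$ in the interior of $\CC_{1/2}$. In particular, $w$ is a viscosity solution of
\begin{equation}\label{graph}
G\big(D^2w,Dw,(x,w)\big)=-c(0)\quad\text{in }B'_{1/2}.
\end{equation}

Fix $x_1\in B'_{1/4}$, and put $X_1=(x_1,w(x_1))$ and $G_0(M)=G(M,0,X_1)-G(0,0,X_1)$. By \eqref{G}, in $B'_{\theta_*}(x_1)$ the function $w$ satisfies
$$
G_0(D^2w)-C\theta_*|D^2w|\le C,\qquad G_0(D^2w)+C\theta_*|D^2w|\ge-C.
$$
If $\e$ is small enough, Lemma \ref{pert} applies and shows that $w$ is $C^{1,\alpha}$ near $x_1$.
\end{proof}

\section{Hausdorff measure estimates}

\begin{proof}[{\bf Proof of Theorem \ref{T3}}]
We may assume that $J$ is open. By \eqref{level}, $\Sigma_s\subset\{u=s\}$. Let $\mathcal N$ be the set of points $X$ such that $u(X)\in J$, $u$ is differentiable at $X$ with $\nabla u(X)\ne0$, and $X$ is not a regular point of $\Sigma_{u(X)}$. We claim that $|\mathcal N|=0$.

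Fix $X_0\in\mathcal N$ and put $s_0=u(X_0)$. Let $L$ be a Lipschitz constant of $u$ near $X_0$, and let $b=|\nabla u(X_0)|/L\in(0,1]$. After a rigid motion, $X_0=0$ and $\nabla u(0)=Lb\,e_{n+1}$. For small $\rho>0$, define
\begin{align*}
\tilde u(X)&=\frac{u(\rho X)-s_0}{L\rho},&\tilde E_t&=\rho^{-1}E_{s_0+L\rho t},\\
\tilde c(t)&=\rho\,c(s_0+L\rho t),&\tilde F(A,\nu,X)&=\rho F(A/\rho,\nu,\rho X).
\end{align*}
The operator $\tilde F$ satisfies (A0)--(A2) with the same constants, and $(\tilde E_t)_{|t|\le2}$ is a Perron family for it in $B_3$. For small $\rho$, the functions $\tilde u$ and $\tilde c$ are $1$-Lipschitz and $|\tilde c|\le1$. Moreover, $\tilde u\to bz$ uniformly in $B_3$ as $\rho\to0$.

Let $\mathfrak m$ be the push-forward of Lebesgue measure on $B_3$ under $\tilde u$. By the weak type estimate for the one-dimensional maximal function, there is $\KK=\KK(n,b)\ge1/b$ such that the closed set
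$$
\mathcal G=\big\{t\in[-b/2,b/2]:\ \mathfrak m([t-\tau,t+\tau])\le\KK\tau\ \text{ for all }\tau>0\big\}
$$
has measure at least $b/2$. The constant $\KK$ does not depend on $\rho$. Hence, for all small $\rho$, we have $|\tilde u-bz|\le\min\{\e_0,b/8\}$ in $B_3$, with $\e_0$ from Theorem \ref{T4}.

For each $t\in\mathcal G$, that theorem applies to the family with level function
$$
X\mapsto\tilde u\big(X+(t/b)e_{n+1}\big)-t.
$$
Consequently, every point of the Borel set
$$
S=\big\{X\in B'_{1/4}\times(-\tfrac34,\tfrac34):\tilde u(X)\in\mathcal G\big\}\subset B_1
$$
is a regular point of $\partial\tilde E_{\tilde u(X)}$. For $x\in B'_{1/4}$, the function $z\mapsto\tilde u(x,z)$ is $1$-Lipschitz and takes every value in $[-b/2,b/2]$ on $(-\frac34,\frac34)$. Thus $|S|\ge\frac b2|B'_{1/4}|$.

Since $\rho S$ is disjoint from $\mathcal N$, the outer measure density of $\mathcal N$ at $X_0$ is not $1$. Lebesgue's density theorem holds for arbitrary sets, and $X_0\in\mathcal N$ was arbitrary. This proves the claim.

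By Rademacher's theorem and the claim, there is a Borel set $Z\subset\Omega$ which contains $\Sing(\Sigma_s)$ for every $s\in J$ and on which $\nabla u=0$ almost everywhere. The coarea formula \cite[3.2.11]{Fed} gives
\begin{equation}\label{coarea}
\int_\R\Hn(Z\cap\{u=s\})\,ds=0,\qquad\int_\R\Hn(\Omega'\cap\{u=s\})\,ds=\int_{\Omega'}|\nabla u|
\end{equation}
for every open $\Omega'\subset\Omega$. Taking a countable exhaustion of $\Omega$, we obtain properties (1) and (2) of partial regularity for almost every $s$. Property (3) follows from (2) and Lemma \ref{smooth}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
Existence is Proposition \ref{exist}. Partial regularity follows from Proposition \ref{lip1} and Theorem \ref{T3}, applied with $c(s)=s$ on countably many compact intervals.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
By Sard's theorem, almost every $s$ is a regular value of $g$. For such $s$, Proposition \ref{exist} shows that the boundary of $E^s$ spans $\Gamma_s$. Partial regularity follows from Proposition \ref{lip2} and Theorem \ref{T3}. The level function is globally Lipschitz, so \eqref{coarea} with $\Omega'=\Omega$ gives finite total area for almost every $s$.
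\end{proof}

\subsection{Final comments}\label{final}

The proof discards a null set of levels in two places: to obtain \eqref{H2}, and in the coarea formula. We do not know whether every Perron solution is partially regular. Nor do we know whether the singular set of almost every solution has Hausdorff dimension less than $n$.

We have not studied regularity up to $\Gamma$, or boundaries for which no domain satisfies \eqref{B}. Uniform ellipticity is used in the blow-up argument. Operators such as the higher order mean curvatures are therefore not covered.

\section{Appendix}

We include the two arguments for graphs used above.

\subsection{A perturbative $C^{1,\alpha}$ estimate}

The following is a version of Caffarelli's theorem \cite[Theorem 8.3]{CC}.

\begin{lemma}\label{pert}
There are universal $\alpha,\kappa\in(0,1)$ with the following property. Let $G_0(0)=0$ and $\PP^-(M-N)\le G_0(M)-G_0(N)\le\PP^+(M-N)$. If a bounded function $w\in C(B'_{2r})$ satisfies
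\begin{equation}\label{ineq}
G_0(D^2w)-\kappa|D^2w|\le k,\qquad G_0(D^2w)+\kappa|D^2w|\ge-k,
\end{equation}
then $w\in C^{1,\alpha}(B'_r)$ and $r\|Dw\|_{L^\infty(B'_r)}\le C(\|w\|_\infty+kr^2)$.
\end{lemma}

\begin{proof}
Solutions of $G_0(D^2w)=0$ have interior $C^{1,2\alpha}$ estimates for a universal $\alpha$ \cite[Corollary 5.7]{CC}. For $\kappa\le\lambda/6$, solutions of \eqref{ineq} have uniform interior H\"older estimates \cite[Proposition 4.10]{CC}, and the operators $G_0$ form a locally compact class.

A compactness argument as $\kappa,k\to0$ then gives universal $\vartheta,\kappa\in(0,\frac12)$ with the following property. If $r=1$, $\|w\|_\infty\le1$ and $k\le\kappa$, there is an affine $\ell$, with universally bounded coefficients, such that $|w-\ell|\le\vartheta^{1+\alpha}$ in $B'_{2\vartheta}$.

The function $\vartheta^{-1-\alpha}(w-\ell)(\vartheta x)$ satisfies the same hypotheses, with the operator $\vartheta^{1-\alpha}G_0(\vartheta^{\alpha-1}\,\cdot)$. Iterating at every point and scaling back proves the lemma.
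\end{proof}

\subsection{Smoothness almost everywhere}

We use Savin's theorem \cite[Theorem 1.1]{Savin} in the following form. Let $H(M,\xi,s,y)$ be elliptic, with $H(0,0,0,y)\equiv0$. Suppose that $H$ is uniformly elliptic and bounded in $C^2$ in a fixed neighborhood of $\{(0,0,0)\}\times B'_1$. Then every viscosity solution of $H=0$ in $B'_1$ whose supremum norm is small enough, in terms of these data, is $C^{2,1/2}$ in $B'_{1/2}$.

\begin{lemma}\label{smooth}
Let $F\in C^\infty$ and let $E$ be a Perron solution of $F=c$. Then $\Sigma$ is a $C^\infty$ hypersurface near $\Hn$-almost every regular point.
\end{lemma}

\begin{proof}
Near a regular point, write $\Sigma$ as the graph of $w$ over its tangent plane. In a small ball, $w$ solves \eqref{graph}, with $c$ in place of $c(0)$, and satisfies \eqref{ineq}. By Theorem \ref{KS}(3), applied to $\pm w$, at almost every $x$ there is a number $a$ such that
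$$
|w(y)-w(x)-Dw(x)\cdot(y-x)|\le a|y-x|^2\quad\text{near }x.
$$
Apply Lemma \ref{pert} to this difference in small balls centered at $x$. We obtain $|Dw(y)-Dw(x)|\le C_x|y-x|$ near $x$. By Stepanov's theorem \cite[3.1.9]{Fed}, $Dw$ is differentiable almost everywhere.

Take a point of differentiability of $Dw$ as the origin, and let $\pi$ be the second order Taylor polynomial of $w$ there. The functions $w_\rho(y)=\rho^{-2}(w-\pi)(\rho y)$ tend to $0$ uniformly in $B'_1$ as $\rho\to0$. They are viscosity solutions $q$ of
$$
G\big(D^2\pi+D^2q,\ D\pi(\rho y)+\rho Dq,\ (\rho y,\pi(\rho y)+\rho^2q)\big)=-c.
$$
For $\rho=0$, the function $q=0$ is a solution, and the linearized operator is elliptic with constant coefficients. The implicit function theorem therefore provides, for small $\rho$, solutions $q_\rho$ vanishing on $\partial B'_1$, with $q_\rho\to0$ in $C^{4,1/2}(\overline{B'_1})$.

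The difference $w_\rho-q_\rho$ solves an equation to which Savin's theorem applies, uniformly in $\rho$. Hence $w$ is $C^{2,1/2}$ near the origin, and it is smooth there by Schauder theory.
\end{proof}

\end{document}
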